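\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem*{notn}{Notation}

\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\inv}{^{-1}}
\newcommand{\triv}{\{1\}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\defbold}{\textbf}

\begin{document}

\title{An entropy gap for groups with abelian normal subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a finitely generated group with an abelian normal subgroup that is not contained in the FC-hypercentre. We prove that simple random walk on $G$ has entropy at least $c\sqrt n$, which is best possible, and that $G$ has growth at least $\exp(cr^{2/3})$. If $G$ has intermediate growth, then the walk is not diffusive along any sequence of times; this settles a problem of Erschler and Zheng for such groups. The proof compares conditional entropies on a lattice of subgroups with a solution of the heat equation on a half-line.
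\end{abstract}

\section{Introduction}

\begin{notn}
Throughout, $G$ is a finitely generated group and $\mu$ is a symmetric probability measure on $G$ whose support $S$ is finite and generates $G$. We call $\mu$ \defbold{lazy} if $1\in S$. We write $|g|$ for word length with respect to $S$ and $V(r)$ for the number of elements of length at most $r$. The random walk is $X_n=\xi_1\cdots\xi_n$, where the $\xi_i$ are independent with law $\mu$. Its \defbold{entropy} is $H(n)=H(X_n)$, with natural logarithms, and its \defbold{speed} is $L(n)=\bE|X_n|$. The letter $\alpha$ denotes a number such that $0<\alpha\le 1/4$ and $\mu(s)\ge\alpha$ for all $s\in S$.
\end{notn}

The \defbold{FC-centre} of $G$ consists of the elements with finitely many conjugates. Factoring out the FC-centre repeatedly, and taking unions at limit stages, one arrives at the \defbold{FC-hypercentre}. In the quotient by the FC-hypercentre, every nontrivial conjugacy class is infinite. This quotient is trivial exactly when $G$ is virtually nilpotent \cite{McL}.

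Virtually nilpotent groups have entropy $O(\log n)$, while the lamplighter group $C_2\wr\bZ$ has entropy of order $\sqrt n$. The \emph{entropy gap problem} asks whether $H(n)\ge c\sqrt n$ in every group that is not virtually nilpotent. A positive answer would give $V(r)\ge\exp(cr^{2/3})$ for these groups. This is stronger than Grigorchuk's Gap Conjecture, which predicts $V(r)\ge\exp(c\sqrt r)$; see \cite{Gri14}. It would also resolve a problem recorded by Erschler and Zheng \cite[\S1]{EZ}. The bound $L(n)\ge c\sqrt n$ holds in every infinite group \cite{LP}, and they ask whether a group of intermediate growth can be \defbold{diffusive}, meaning that $L(n)=O(\sqrt n)$, or at least \defbold{lacunary diffusive}, meaning that $\liminf L(n)/\sqrt n<\infty$.

The classical tools stop short of these exponents. The argument of Milnor \cite{Mil}, used also by Rosset \cite{Ros}, gives $V(r)\ge\exp(c\sqrt r)$ when some element has infinitely generated normal closure. Grigorchuk \cite{Gri89} obtained the same bound for residually nilpotent groups that are not virtually nilpotent. For groups of exponential growth, Varopoulos's bound on return probabilities \cite{Var} gives $H(n)\ge cn^{1/3}$. The bound $c\sqrt n$ is known for permutational wreath products, where entropy can be estimated by counting the points of an inverted orbit; see \cite{AV,BE}. That method relies on a set of lamps permuted by the group, and a general module has no such basis. Our main result requires no basis and no splitting.

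\begin{thm}\label{main}
Suppose that some quotient of $G$ has one of the following:
\begin{enumerate}[(i)]
\item an abelian normal subgroup not contained in the FC-hypercentre;
\item a nonabelian subgroup with infinitely many conjugates, any two distinct ones of which centralize each other;
\item a linear representation, over any field, and an element $z$ such that the image of $z-1$ has finite dimension but generates a submodule of infinite dimension.
\end{enumerate}
Then there is $c>0$ such that $H(n)\ge c\sqrt n$ for all large $n$.
\end{thm}

\begin{cor}\label{maincor}
Let $G$ be as in Theorem~\ref{main}. Then there is $c>0$ such that $V(r)\ge\exp(cr^{2/3})$ for all large $r$. If $G$ has subexponential growth, then $L(n)/\sqrt n\to\infty$, so $G$ is not lacunary diffusive.
\end{cor}

In particular, the entropy gap holds for all virtually soluble groups. Underlying case (i) is an explicit inequality, valid in every group.

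\begin{defn}
Let $z\in G$ have normal closure $N$. Write $d(z)$ for the supremum of the dimensions of $F\otimes_\bZ N/[N,N]$, as $F$ ranges over the prime fields.
\end{defn}

\begin{thm}\label{explicit}
Suppose $\mu$ is lazy. Then for all $z\in G\setminus\triv$ and $n\ge1$,
\[
H(2n)\ \ge\ \min\Bigl\{\frac{d(z)}{8},\ \frac{\sqrt{\alpha n}}{32},\ \frac{\alpha n}{8|z|^2}\Bigr\}.
\]
\end{thm}

\begin{rem}
We do not solve the entropy gap problem or the problem of Erschler and Zheng for arbitrary groups. Theorem~\ref{main} says nothing about simple groups, for example. In Section~\ref{sec:further} we indicate what the method gives for residually-$p$ groups.
\end{rem}

\paragraph{Attribution}
Bounding a set function by a concave curve that evolves under a diffusion is an idea of Lov\'asz and Simonovits \cite{LS}. We use it with subgroups in place of sets and conditional entropy in place of probability, and we add a source term. The choice of $K$ in the proof of Theorem~\ref{ranked} is modelled on the Harder--Narasimhan filtration. The switching argument in Lemma~\ref{finiterank} is the usual one for lamplighter groups \cite{KV}, and the passage from entropy to growth and speed is standard; see \cite{Ers}.

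\section{Preliminaries}

Put $\delta_n=H(n+1)-H(n)$. The sequence $(\delta_n)$ is nonnegative and nonincreasing \cite[\S1]{KV}, so $\delta_n\le H(n)/n$ for $n\ge1$. Passing to a quotient of $G$ does not increase entropy or word length, and it preserves laziness and the bound $\mu(s)\ge\alpha$ on the support. We write $\tv$ for the total variation distance between laws, normalized to lie in $[0,1]$.

\begin{lem}\label{tvlem}
If $\mu$ is lazy, then $\tv(X_nz,X_n)\le|z|\sqrt{2\delta_n/\alpha}$ for all $z\in G$.
\end{lem}

\begin{proof}
Since $H(X_{n+1}\mid\xi_{n+1})=H(n)$, the number $\delta_n$ is the mutual information of $\xi_{n+1}$ and $X_{n+1}$. Pinsker's inequality therefore gives
\[
\delta_n\ge 2\sum_{s\in S}\mu(s)\,\tv(X_ns,X_{n+1})^2 .
\]
Thus $\tv(X_ns,X_{n+1})\le\sqrt{\delta_n/(2\alpha)}$ for each $s\in S$, including $s=1$. This proves the lemma for $z\in S$. The general case follows from the triangle inequality, as $\tv$ is invariant under right translation.
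\end{proof}

\begin{defn}
For a subgroup $U$ of $G$, let
\[
m_n(U)=H(X_n\mid X_nU)=H(n)-H(X_nU),
\]
where $X_nU$ is regarded as a random left coset. Note that $0\le m_n(U)\le H(n)$.
\end{defn}

\begin{lem}\label{mlem}
Let $U$, $U'$ and $W$ be subgroups of $G$.
\begin{enumerate}[(i)]
\item If $W$ contains $U$ and $U'$, then $m_n(U)+m_n(U')\le m_n(U\cap U')+m_n(W)$.
\item We have $m_{n+1}(U)\le\delta_n+\sum_{s\in S}\mu(s)\,m_n(sUs\inv)$.
\item If $U$ is normal, then $m_n(U)\le m_{n+1}(U)$.
\item If $1\ne z\in U$, then $m_n(U)\ge\frac12\bigl(1-\tv(X_nz,X_n)\bigr)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The coset $X_n(U\cap U')$ carries the same information as the pair $(X_nU,X_nU')$. The coset $X_nW$ is determined by either member of the pair, so its entropy is at most their mutual information. Hence
\[
H(X_n(U\cap U'))+H(X_nW)\le H(X_nU)+H(X_nU').
\]

(ii) As $xsU=x(sUs\inv)s$, we have
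\[
H(X_{n+1}U)\ge H(X_{n+1}U\mid\xi_{n+1})=\sum_{s\in S}\mu(s)\,H\bigl(X_n(sUs\inv)\bigr).
\]
Now subtract both sides from $H(n+1)=H(n)+\delta_n$.

(iii) When $U$ is normal, $H(X_{n+1}\mid X_{n+1}U,\xi_{n+1})=m_n(U)$. Removing $\xi_{n+1}$ from the conditioning cannot decrease the entropy.

(iv) Let $\nu$ be the law of $X_n$. Let $C$ be a left coset of $U$ with mass $p=\nu(C)>0$, and let $x_0$ be a point of $C$ of largest mass. The contribution of $C$ to $m_n(U)$ is at least $p\log(p/\nu(x_0))\ge p-\nu(x_0)$. Since $x_0z\in C\setminus\{x_0\}$,
\[
\sum_{x\in C}\min\{\nu(x),\nu(xz)\}\le\bigl(p-\nu(x_0)\bigr)+\nu(x_0z)\le2\bigl(p-\nu(x_0)\bigr).
\]
The left-hand sides, summed over all $C$, give $1-\tv(X_nz,X_n)$.
\end{proof}

\section{Ranked families of subgroups}

Lemma~\ref{mlem}(ii) says that conditional entropy is carried from a subgroup to its conjugates, with at most $\delta_n$ added at each step. To turn this into a diffusion in one dimension, we need a notion of size for subgroups.

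\begin{defn}
A \defbold{ranked family} in $G$ is a set $\mc L$ of subgroups that contains $\triv$ and is closed under conjugation and finite intersections, together with a function $\rk:\mc L\to\{0,1,2,\dots\}$ such that:
\begin{enumerate}[(i)]
\item $\rk$ is invariant under conjugation, and $\rk\triv=0$;
\item $\rk U<\rk U'$ whenever $U$ is a proper subgroup of $U'$;
\item any $U,U'\in\mc L$ are contained in some $W\in\mc L$ with $\rk W+\rk(U\cap U')\le\rk U+\rk U'$.
\end{enumerate}
A member of $\mc L$ is called \defbold{normal} if it is normal in $G$.
\end{defn}

If $K$ is a normal member of $\mc L$, then $\{U/K: K\le U\in\mc L\}$ is a ranked family in $G/K$, with $\rk(U/K)=\rk U-\rk K$.

\begin{prop}\label{heat}
Suppose $\mu$ is lazy, and let $\mc L$ be a ranked family in $G$. Let $n\ge1$ and $\theta\ge0$, and suppose that $m_{2n}(K)\le\theta\rk K$ for every normal member $K$ of $\mc L$. Then there is an integer $t$ with $n<t\le2n$ such that
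\[
m_t(U)\le\Bigl(\theta+\frac{4H(2n)}{\sqrt{\alpha n}}\Bigr)\rk U\qquad\text{for all }U\in\mc L.
\]
\end{prop}

\begin{proof}
Define functions $f_j$ on $\{1,2,\dots\}$ by $f_0=0$ and
\[
f_{j+1}(k)=\alpha f_j(k-1)+(1-2\alpha)f_j(k)+\alpha f_j(k+1)+\delta_j\mathbf 1_{k=1},
\]
with the convention $f_j(0)=f_j(1)$. Each $f_j$ is nonnegative. The differences $f_j(k)-f_j(k+1)$ satisfy the same recursion for $k\ge1$, with the value $0$ at $k=0$, so they too are nonnegative. Thus
\[
F_j(k)=\theta k+f_j(1)+\dots+f_j(k)\qquad(k\ge0)
\]
is a nondecreasing concave function of $k$ with $F_j(0)=0$. Summing the recursion gives
\begin{equation}\label{rec}
F_{j+1}(k)=\delta_j+\alpha F_j(k-1)+(1-2\alpha)F_j(k)+\alpha F_j(k+1)\qquad(k\ge1).
\end{equation}

We claim that $m_j(U)\le F_j(\rk U)$ for all $U\in\mc L$ and $0\le j\le2n$. For normal members this follows from the hypothesis and Lemma~\ref{mlem}(iii). For $j=0$ it is trivial. Assume that it holds for some $j<2n$, and let $U\in\mc L$ be a member of rank $k$ that is not normal. Choose $s\in S$ such that $U'=sUs\inv$ differs from $U$. As $U$ and $U'$ have the same rank, neither contains the other, so $\rk(U\cap U')=k-i$ for some $i\ge1$. They are therefore both contained in a member of rank at most $k+i$. By Lemma~\ref{mlem}(i) and concavity,
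\[
m_j(U)+m_j(U')\le F_j(k-i)+F_j(k+i)\le F_j(k-1)+F_j(k+1).
\]
In the sum in Lemma~\ref{mlem}(ii), the terms belonging to $1$ and $s$ each have weight at least $\alpha$. Separate out weight $\alpha$ from both, and bound $m_j$ by $F_j(k)$ in all that remains. By \eqref{rec}, the result is $m_{j+1}(U)\le F_{j+1}(k)$. This proves the claim.

Since $F_t(k)\le(\theta+f_t(1))k$, it remains to find a time $t$ at which $f_t(1)$ is small. Let $(Z_i)$ be the random walk on $\bZ$, started at $0$, whose steps are $-1,0,1$ with probabilities $\alpha,1-2\alpha,\alpha$. Extend $f_j$ to $\bZ$ by $f_j(1-k)=f_j(k)$. The recursion becomes the heat equation for $(Z_i)$ with sources at $0$ and $1$, so
\[
f_t(1)=\sum_{j<t}\delta_j\,q_{t-1-j},\qquad\text{where }q_i=\bP(Z_i\in\{0,1\}).
\]
We have $q_0=1$. For $i\ge1$, Fourier inversion and the bound $\alpha\le1/4$ give
\[
q_i\le\frac2\pi\int_0^\pi\bigl(1-4\alpha\sin^2(x/2)\bigr)^i\,dx
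\le\frac2\pi\int_0^\infty e^{-4\alpha ix^2/\pi^2}\,dx\le\frac1{\sqrt{\alpha i}}.
\]
Consequently
\[
\sum_{t=1}^{2n}f_t(1)\le H(2n)\sum_{i<2n}q_i\le H(2n)\bigl(1+2\sqrt{2n/\alpha}\bigr)\le4H(2n)\sqrt{n/\alpha}.
\]
Hence $f_t(1)\le4H(2n)/\sqrt{\alpha n}$ for one of the $n$ integers $t$ with $n<t\le2n$.
\end{proof}

We can remove the hypothesis on normal members by factoring out a suitable one.

\begin{thm}\label{ranked}
Suppose $\mu$ is lazy, and let $\mc L$ be a ranked family in $G$. Let $z\ne1$ lie in a member $U$ of $\mc L$ of rank $k$. Let $D$ be the least rank of a normal member containing $z$, with $D=\infty$ if there is none. Then for all $n\ge1$,
\[
H(2n)\ \ge\ \min\Bigl\{\frac{D}{8k},\ \frac{\sqrt{\alpha n}}{32k},\ \frac{\alpha n}{8|z|^2}\Bigr\}.
\]
\end{thm}

\begin{proof}
Write $h=H(2n)$ and $\theta=1/(8k)$. We may assume that $h<\theta D$ and $h<\alpha n/(8|z|^2)$.

Since $X_{2n}$ has finite support, $m_{2n}$ takes only finitely many values. We can thus choose a normal member $K$ that maximizes $m_{2n}(K)-\theta\rk K$. Comparison with $\triv$ gives $\theta\rk K\le h$. So $\rk K<D$, and therefore $z\notin K$.

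We now work in $G/K$, indicating the corresponding objects by bars. For a normal member $K'\ge K$, the choice of $K$ gives
\[
\bar m_{2n}(K'/K)=m_{2n}(K')-m_{2n}(K)\le\theta\rk(K'/K).
\]
So Proposition~\ref{heat} applies in $G/K$. There is a member $W$ of $\mc L$ containing $U$ and $K$ with $\rk(W/K)\le k$, and we obtain $t$ with $n<t\le2n$ such that
\[
\bar m_t(W/K)\le\frac18+\frac{4kh}{\sqrt{\alpha n}}.
\]
On the other hand $\bar\delta_t\le\bar H(t)/t\le h/n$, so by Lemma~\ref{tvlem},
\[
\tv(\bar X_t\bar z,\bar X_t)\le|z|\sqrt{2h/(\alpha n)}\le\tfrac12 .
\]
As $1\ne\bar z\in W/K$, Lemma~\ref{mlem}(iv) gives $\bar m_t(W/K)\ge1/4$. Comparing the two bounds, we find that $h\ge\sqrt{\alpha n}/(32k)$.
\end{proof}

\section{Lower bounds on entropy}

\begin{proof}[Proof of Theorem~\ref{explicit}]
Let $N$ be the normal closure of $z$, and let $F$ be a prime field such that $M=F\otimes_\bZ N/[N,N]$ is nonzero. The kernel of $N\to M$ is normal in $G$. After factoring it out, we may regard $N$ as a $G$-invariant additive subgroup of $M$ that contains a nonzero multiple of each nonzero vector. The vector $z$ generates $M$ as an $FG$-module, and in particular it is nonzero.

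The subgroups $N\cap E$, for $E$ a finite-dimensional subspace of $M$, form a ranked family with $\rk(N\cap E)=\dim E$. The element $z$ lies in a member of rank $1$, and any normal member containing $z$ spans $M$. Theorem~\ref{ranked} gives the required inequality with $\dim M$ in place of $d(z)$. Now take the supremum over $F$.
\end{proof}

Theorem~\ref{explicit} does not detect modules of finite rank, such as those of polycyclic groups. These need a separate argument.

\begin{lem}\label{finiterank}
Suppose $\mu$ is lazy. Let $A$ be a torsion-free abelian normal subgroup of $G$, and let $E$ be a finite-dimensional irreducible $\bQ G$-submodule of $\bQ\otimes A$. Suppose that some $z\in A\cap E$ has infinitely many conjugates. Then there is $c>0$ such that $H(n)\ge c\sqrt n$ for all large $n$.
\end{lem}

\begin{proof}
If the image of $G$ in $\mathrm{GL}(E)$ is not virtually soluble, then $G$ is nonamenable by the Tits alternative \cite{Tits}. By Kesten's theorem \cite{Kes}, $\max_x\bP(X_n=x)$ then decays exponentially, so $H(n)$ grows linearly.

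Otherwise, by the Lie--Kolchin--Mal'cev theorem \cite[Chapter~3]{Weh}, a normal subgroup $G_0$ of finite index acts by triangular matrices on $\overline{\bQ}\otimes E$. By Clifford's theorem this action is completely reducible, so it is diagonalizable. Since $z$ has an infinite orbit, there are a linear map $\lambda:E\to\overline{\bQ}$ and a character $\chi:G_0\to\overline{\bQ}^{\times}$ with infinite image such that
\[
\lambda(z)\ne0,\qquad\lambda(gv)=\chi(g)\lambda(v)\quad(g\in G_0,\ v\in E).
\]
The group $\chi(G_0)$ is finitely generated and infinite, so it contains an element that is not a root of unity. By Kronecker's theorem, there is an absolute value $\|\cdot\|$ on $\overline{\bQ}$ such that $\|\chi\|$ is not identically $1$.

As $H$ is nondecreasing, we may replace $\mu$ by a convolution power and assume that $1,z\in S$. For small $\varepsilon>0$ we can then write $\mu=\varepsilon\eta+(1-\varepsilon)\mu_0$, where $\eta$ is uniform on $\{1,z\}$ and $\mu_0$ has support $S$. Generate the steps of the walk independently as follows. With probability $\varepsilon$, call $j$ a \emph{switch time}, put $y_j=1$, and put $\xi_j=z^{e_j}$, where $e_j$ is a fair random bit. Otherwise let $\xi_j=y_j$ have law $\mu_0$. With $Y_j=y_1\cdots y_j$, we have
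\begin{equation}\label{switch}
X_n=\Bigl(\prod_j Y_jz^{e_j}Y_j\inv\Bigr)Y_n,
\end{equation}
where $j$ runs over the switch times up to $n$.

Let $\tau_1<\tau_2<\cdots$ be the switch times $j$ at which $Y_j\in G_0$. These are renewal times, and their gaps have finite mean because $G/G_0$ is finite. Each element of $G_0$ occurs as $Y_{\tau_i}\inv Y_{\tau_{i+1}}$ with positive probability. So $R_i=\log\|\chi(Y_{\tau_i})\|$ is a real random walk with nonconstant steps. The Kolmogorov--Rogozin inequality \cite{Ess} provides a constant $C$ such that
\[
\bP(|R_i-R_{i'}|\le\log3)\le C|i-i'|^{-1/2}\qquad(i\ne i').
\]
Put $\ell=\lfloor c_1n\rfloor$, where $c_1>0$ is small. By Markov's inequality there is a constant $C'$ such that, for large $n$, the following both hold with probability at least $1/2$: we have $\tau_\ell\le n$, and at most $C'\ell^{3/2}$ ordered pairs $(i,i')$ in $\{1,\dots,\ell\}^2$ satisfy $|R_i-R_{i'}|\le\log3$.

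On this event, Tur\'an's theorem gives a set $I\subseteq\{1,\dots,\ell\}$ of size at least $\sqrt\ell/C'$ such that the numbers $R_i$, for $i\in I$, differ pairwise by more than $\log3$. We can choose $I$ without reference to the bits $e_j$. The sums $\sum_{i\in I}e_{\tau_i}\chi(Y_{\tau_i})\lambda(z)$ are distinct for distinct values of $(e_{\tau_i})_{i\in I}$, because in the difference of two such sums the largest term dominates. By \eqref{switch}, conditional on all the data other than these $|I|$ bits, $X_n$ is uniform on a set of size $2^{|I|}$. Hence $H(n)\ge(\log2)\sqrt\ell/(2C')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\tilde\mu$ be the average of $\mu$ and the point mass at $1$. The $\tilde\mu$-walk at time $n$ has the law of $X_B$, where $B$ is an independent binomial variable with values in $\{0,\dots,n\}$. Its entropy is therefore at most $H(n)+\log(n+1)$, so we may assume that $\mu$ is lazy. We may also replace $G$ by a quotient whenever convenient.

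(i) After factoring out the FC-hypercentre, $G$ has a nontrivial abelian normal subgroup $A$, and every nontrivial conjugacy class is infinite. If $A$ contains an element $z$ of prime order, then the normal closure of $z$ is an infinite elementary abelian group. So $d(z)=\infty$, and Theorem~\ref{explicit} applies. Otherwise $A$ is torsion-free. Take $z\in A\setminus\triv$, and let $M$ be the submodule of $\bQ\otimes A$ that it generates. If $M$ has infinite dimension, then again $d(z)=\infty$. If $M$ has finite dimension, then it contains an irreducible submodule $E$. We have $A\cap E\ne\triv$, so Lemma~\ref{finiterank} applies.

(ii) Let $B_i$, for $i\in I$, be the conjugates in question, and let $N$ be the subgroup they generate. Suppose that a product of elements $b_i\in B_i$, with distinct indices, is central in $N$. Then each $b_i$ centralizes $B_i$, and so is itself central in $N$. After factoring out the centre of $N$, we may therefore assume that $N$ is the restricted direct product of nontrivial groups $B_i$, which $G$ permutes transitively. The finite subproducts form a ranked family, the rank being the number of factors. Its only normal member is $\triv$, so Theorem~\ref{ranked} applies with $D=\infty$.

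(iii) Let $M$ be the representation, which we may assume to be faithful. For a finite-dimensional subspace $E$ of $M$, let
\[
U(E)=\{g\in G:(g-1)M\subseteq E\}.
\]
This is a subgroup, and $U(E)\cap U(E')=U(E\cap E')$. For a subgroup $U$ of this form, let $[U]$ be the sum of the spaces $(g-1)M$ for $g\in U$, and put $\rk U=\dim[U]$. Then $U=U([U])$, so the rank is strictly increasing. Moreover $[U\cap U']\subseteq[U]\cap[U']$, and $U([U]+[U'])$ contains both $U$ and $U'$. We thus have a ranked family, and $z$ lies in one of its members. If $U$ is a normal member, then $[U]$ is a finite-dimensional submodule, so $z\notin U$. Again Theorem~\ref{ranked} applies with $D=\infty$.
\end{proof}

\begin{cor}
If $G$ is virtually soluble, then either $G$ is virtually nilpotent or there is $c>0$ such that $H(n)\ge c\sqrt n$ for all large $n$.
\end{cor}

\begin{proof}
If $G$ is not virtually nilpotent, then its quotient by the FC-hypercentre is infinite and virtually soluble. This quotient has a nontrivial abelian normal subgroup and trivial FC-hypercentre, so Theorem~\ref{main}(i) applies.
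\end{proof}

\section{Growth and speed}

We use two standard estimates. The Varopoulos--Carne bound \cite{Car} states that $\bP(X_n=x)\le2\exp(-|x|^2/2n)$. Taking logarithms and averaging, we obtain
\begin{equation}\label{vc}
L(n)^2\le2n\bigl(H(n)+\log2\bigr).
\end{equation}
Conditioning on $|X_n|$, which takes at most $n+1$ values, gives
\begin{equation}\label{vol}
H(n)\le\bE\log V(|X_n|)+\log(n+1).
\end{equation}

\begin{proof}[Proof of Corollary~\ref{maincor}]
The function $V$ is submultiplicative, so \eqref{vol} implies that for every integer $r\ge1$,
\begin{equation}\label{vol2}
H(n)\le\bigl(L(n)/r+1\bigr)\log V(r)+\log(n+1).
\end{equation}
By Theorem~\ref{main}, $H(n)\ge c\sqrt n$ for large $n$. In particular $\log(n+1)\le H(n)/2$ for large $n$, and $L(n)\le2\sqrt{nH(n)}$ by \eqref{vc}. Substituting these bounds in \eqref{vol2} gives
\[
\log V(r)\ge\frac14\min\Bigl\{H(n),\ \frac r2\sqrt{H(n)/n}\Bigr\}
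\ge\frac14\min\Bigl\{c\,n^{1/2},\ \frac{\sqrt c}2\,r\,n^{-1/4}\Bigr\}.
\]
The first assertion follows on taking $n=\lceil r^{4/3}\rceil$.

For the second, fix $r$ in \eqref{vol2} and let $n\to\infty$. We obtain
\[
\liminf_{n\to\infty}\frac{L(n)}{\sqrt n}\ge\frac{cr}{\log V(r)} .
\]
If $G$ has subexponential growth, then the right-hand side tends to infinity with $r$.
\end{proof}

Theorem~\ref{explicit} also gives information when $d(z)$ is finite. For $\beta<1/2$ the next statement can be proved by Milnor's counting argument; its interest lies in the range $1/2\le\beta<2/3$.

\begin{prop}\label{milnor}
Suppose that $V(r)\le\exp(Cr^\beta)$ for all $r$, where $0<\beta<2/3$. Then there is a constant $C'$ such that $d(z)\le C'|z|^{\beta/(1-\beta)}$ for all $z\in G$.
\end{prop}

\begin{proof}
We may assume that $\mu$ is lazy and that $z\ne1$. By \eqref{vol} and Jensen's inequality, $H(n)\le CL(n)^\beta+\log(n+1)$. Together with \eqref{vc}, this yields $H(n)\le C_1n^\gamma$ for some constant $C_1$, where $\gamma=\beta/(2-\beta)<1/2$.

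Take $n=\lceil C_2|z|^{2/(1-\gamma)}\rceil$. If $C_2$ is large enough, independently of $z$, then $H(2n)$ is smaller than both the second and the third term in Theorem~\ref{explicit}. Hence $d(z)\le8H(2n)\le8C_1(2n)^\gamma$. The result follows, since $2\gamma/(1-\gamma)=\beta/(1-\beta)$.
\end{proof}

\section{Further remarks on residually-$p$ groups}\label{sec:further}

We do not know whether Grigorchuk's bound $\exp(c\sqrt r)$ is attained by a residually-$p$ group. Proposition~\ref{milnor} restricts any such example: apart from elements whose normal closure has finite rank, word length must be at least linear in the depth in the lower central series.

\begin{cor}\label{prop}
Let $G$ be a dense subgroup of a pro-$p$ group $P$, and suppose that $V(r)\le\exp(Cr^\beta)$ for all $r$, where $0<\beta<2/3$. Let $z\in G$, and let $N$ be the closed normal subgroup of $P$ generated by $z$.
\begin{enumerate}[(i)]
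\item The group $N$ is topologically finitely generated.
\item If $N$ has infinite rank and $z\in\gamma_m(P)$, then $|z|\ge c\,m^{(1-\beta)/\beta}$, where $c>0$ is independent of $z$ and $m$.
\end{enumerate}
\end{cor}

\begin{proof}
The normal closure of $z$ in $G$ is dense in $N$. So $M=N/\Phi(N)$ has dimension $d\le d(z)$, and (i) follows from Proposition~\ref{milnor}.

For (ii), let $N_3=N^{p^2}[N,N]^p\gamma_3(N)$ be the third term of the lower $p$-series of $N$, all subgroups being closed. The factors of the series
\[
N\ge\Phi(N)\ge[N,N]N_3\ge N_3
\]
are quotients of the $P$-modules $M$, $M$ and $M\otimes M$ respectively. These modules have series of lengths at most $d$, $d$ and $2d$ on whose factors $P$ acts trivially. Hence $\gamma_{4d}(P)$ centralizes $N/N_3$, by Kaloujnine's theorem on the stabilizer of a normal series.

If $m\ge4d$, then $N\le\gamma_{4d}(P)$, so $[N,N]\le N_3$. This forces $[N,N]\le N^{p^2}$. Thus $N$ is powerful and finitely generated, and so it has finite rank \cite[Chapter~3]{DDMS}, contrary to hypothesis. Therefore $m<4d(z)$, and Proposition~\ref{milnor} completes the proof.
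\end{proof}

We end by comparing the bounds with known examples.

\begin{ex}
\begin{enumerate}[(i)]
\item The group $C_2\wr\bZ$ satisfies hypothesis (i) of Theorem~\ref{main} and has entropy of order $\sqrt n$. So the exponent $1/2$ cannot be improved. The group is also diffusive, so the second assertion of Corollary~\ref{maincor} needs its hypothesis on growth.
\item Bartholdi and Erschler \cite{BE} constructed permutational wreath products over the first Grigorchuk group, with finite abelian lamps, whose growth is $\exp(r^{\alpha_0})$ with $\alpha_0\approx0.7674$. These groups satisfy hypothesis (i). So the exponent in Corollary~\ref{maincor} cannot be raised above $\alpha_0$. We do not claim that $2/3$ is optimal.
\item Suppose that $\mu$ is lazy and that $d(z)=\infty$ for some $z\in G$. Then Theorem~\ref{explicit} gives $\liminf H(n)/\sqrt n\ge\sqrt\alpha/46$. This constant does not depend on the group, the module or the element $z$.
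\end{enumerate}
\end{ex}

\end{document}
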